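\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\scrG{{\mathcal G}}
\def\scrH{{\mathcal H}}
\def\scrL{{\mathcal L}}
\def\scrZ{{\mathcal Z}}
\def\Sph{{\mathrm S}^{d-1}}
\def\eps{\varepsilon}

\title{Kinetic transport of an interacting gas in a periodic array of scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Boltzmann-Grad limit of the periodic Lorentz gas is a linear kinetic equation with memory. Its derivation assumes that the moving particles ignore one another, and we remove this assumption. We show that hard spheres which collide both with each other and with a periodic array of scatterers obey a nonlinear kinetic equation on an extended phase space. This holds in every dimension $d\geq 2$, with no relation between the two radii, on a time interval of Lanford type that is independent of the array. Starting instead from the Boltzmann equation in the perforated domain, we obtain the same equation for all times and for large data. On the superdiffusive scale $\sqrt{t\log t}$, the Newtonian gas obeys a nonlinear heat equation for its energy distribution.
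\end{abstract}

\maketitle

A dilute gas inside a crystal undergoes two kinds of collisions: with the fixed scatterers, and among its own particles. Each has been derived from Newton's laws in the absence of the other. The first kind gives the Lorentz gas \cite{Lorentz}. For random scatterers its low-density (Boltzmann-Grad) limit is the linear Boltzmann equation, by work of Gallavotti \cite{Gallavotti}, Spohn \cite{Spohn78}, and Boldrighini, Bunimovich and Sinai \cite{BBS}. For periodic scatterers that equation is false \cite{BGW}, \cite{Golse}. Marklof and Str\"ombergsson \cite{partI}, \cite{partII} proved that the limit is instead a flight process with memory, and computed its kernel in dimension two \cite{MS2d}; see also Caglioti and Golse \cite{CG}. The second kind of collision gives the nonlinear Boltzmann equation. Lanford \cite{Lanford} derived it for short times (cf.~\cite{GST}), and Deng, Hani and Ma \cite{DHM} for the lifespan of a regular solution; see \cite{OpenAI} for radial potentials.

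In this paper we treat both kinds at once. Only the second exchanges energy, so it is indispensable for thermalization and heat transport. We derive a nonlinear equation, \eqref{PDE} below, in which a collision between two particles erases their memory of the lattice. Theorem~\ref{NewtonThm} obtains it from Newton's laws. Theorem~\ref{GlobalThm} obtains it, globally in time, from the solutions of DiPerna and Lions \cite{DL}. Theorem~\ref{HeatThm} passes from Newton's laws to a nonlinear parabolic equation. Theorems~\ref{NewtonThm} and \ref{HeatThm} allow arbitrarily many collisions with scatterers, but only a fraction of the mean time between binary collisions. In this respect they fall short of what \cite{DHM} achieves without scatterers.

The closest earlier result known to us is due to Bernard, Caglioti and Golse \cite{BCG}, who homogenized a \emph{linear} Boltzmann equation in a planar domain with absorbing holes. Lanford's theorem has been extended to fixed boundaries by Dolmaire \cite{Dolmaire} and Le Bihan \cite{LeBihan}. These proofs follow trajectories pointwise. Here the boundary has a diverging number of components, trajectories have no pointwise limit, and densities converge only weakly, which is not enough for a quadratic collision term. We use instead the fact that the two outgoing velocities of a collision are random enough to average out these oscillations. The underlying estimate is a variant of the averaging lemma of Golse, Lions, Perthame and Sentis \cite{GLPS}, and of Lions' compactness theorem for the gain term \cite{Lions}.

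\centerline{-----}

The plan is as follows. We first recall what is needed about a single particle, write down the limiting equation, and prove the averaging estimate. We then state and prove the three theorems in turn.

\centerline{-----}

Fix a lattice $\scrL\subset\RR^d$ of covolume one, $d\geq2$. In macroscopic coordinates the scatterers are the balls of radius $\rho^d$ centered at the points of $\rho^{d-1}\scrL$. Let $\Omega_\rho$ be the complement of their union, and put $\scrZ=\RR^d\times\RR^d$. It is convenient to follow particles into the past. For $z=(x,v)\in\scrZ$ with $x\in\Omega_\rho$, let $\gamma^\rho_\tau(z)$ be the position and velocity, at time $-\tau$, of the billiard trajectory that is at $z$ at time $0$. We call $\tau\geq0$ the \emph{lag}. For $x\notin\Omega_\rho$ put $\gamma^\rho_\tau(z)=z$. Each map $\gamma^\rho_\tau$ preserves Lebesgue measure and speed. A bounded region meets $O(\rho^{-d(d-1)})$ scatterers, each of cross section $O(\rho^{d(d-1)})$. Hence, for $z$ restricted to a compact set and $0\leq\delta\leq1$,
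\begin{equation}\label{short}
\operatorname{Leb}\{(x,v):\text{the segment } x+[-\delta,\delta]v\text{ meets a scatterer}\}=O(\delta+\rho^d).
\end{equation}

We use the following result from \cite{partII}, in the form given in \cite[Theorem 1]{MS2d}. Suppose the initial point has an absolutely continuous law. Then, as $\rho\to0$, the flight lengths $\xi_1,\xi_2,\ldots$ and the directions $u_1,u_2,\ldots\in\Sph$ after successive reflections converge in law, jointly with the initial point. Given the initial direction $u_0$, the first $n$ of them have limiting density
\begin{equation}\label{kernels}
p(u_0,\xi_1,u_1)\prod_{k=2}^n p_0(u_{k-2};u_{k-1},\xi_k,u_k).
\end{equation}
The kernels $p$, $p_0$ are invariant under rotations and independent of $\scrL$, and $\sum\xi_k=\infty$ almost surely. For $d=2$ the kernels are given explicitly in \cite{MS2d}.

Let $\PP_z$ be the law of the path $\gamma=(\gamma_\tau)_{\tau\geq0}$ obtained by running this flight process backwards from $z=(x,v)$ at speed $|v|$, and let $\EE_z$ be its expectation. By reversibility of the billiard, for every absolutely continuous probability measure $\Lambda$ on $\scrZ$,
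\begin{equation}\label{MS}
\text{if $z$ has law $\Lambda$, then $\gamma^\rho(z)$ converges in law to }\int\PP_z\,d\Lambda(z),
\end{equation}
in the Skorokhod topology. The laws $\PP_z$ are images of a single law under translation, rotation and change of speed, so they are weakly continuous in $z$ for $v\neq0$. Under $\PP_z$ a given lag is almost surely not a reflection time. If $\Lambda$ has density at most $C$, then so does $\gamma^\rho_\tau(z)$, and hence so does the limit $\gamma_\tau$.

For $v,w\in\RR^d$ and $\omega\in\Sph$ put
\begin{equation}
v'=v+(\omega\cdot(w-v))\,\omega,\qquad w'=w-(\omega\cdot(w-v))\,\omega .
\end{equation}
The hard-sphere collision operator is $Q(f,f)=Q^+(f,f)-fLf$, where
\begin{align}
Q^+(f,g)(v)&=\iint(\omega\cdot(w-v))_+\,f(v')g(w')\,d\omega\,dw,\\
Lf(v)&=\iint(\omega\cdot(w-v))_+\,f(w)\,d\omega\,dw .
\end{align}
The unknown in our limiting equation is a density $F(t,x,v,\xi,u_+)$. Here $\xi$ is the distance to the next scatterer and $u_+$ is the direction after hitting it. With $u=v/|v|$ and $f=\iint F\,d\xi\,du_+$, the equation reads
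\begin{multline}\label{PDE}
\big[\partial_t+v\cdot\nabla_x-|v|\partial_\xi\big]F
=|v|\int_{\Sph}F(t,x,|v|u_0,0,u)\,p_0(u_0;u,\xi,u_+)\,du_0\\
+p(u,\xi,u_+)\,Q^+(f,f)-F\,Lf,
\end{multline}
with $F|_{t=0}=f_0(x,v)\,p(u,\xi,u_+)$. The first line is the Kolmogorov equation of the Markov process of \cite{partII}, which has invariant density $p$. Both the initial datum and the source are proportional to $p$. Duhamel's formula, integrated over $\xi$ and $u_+$, therefore gives a closed equation for the physical density:
\begin{equation}\label{K}
f(t,z)=\EE_z\,\Psi_t\big(\gamma;f_0,Lf,Q^+(f,f)\big),
\end{equation}
where
\begin{equation}\label{Psi}
\Psi_t(\gamma;f_0,a,b)=f_0(\gamma_t)\,e^{-\int_0^ta(t-r,\gamma_r)dr}
+\int_0^tb(t-\tau,\gamma_\tau)\,e^{-\int_0^\tau a(t-r,\gamma_r)dr}\,d\tau .
\end{equation}
By a \emph{solution} we shall mean a function $f\geq0$ that satisfies \eqref{K} for each $t$ and almost every $z$.

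\centerline{-----}

Call a sequence of real functions $g_n(y,v)$, $y=(t,x)\in\RR^{1+d}$, \emph{negligible} if the $g_n$ are uniformly bounded, are supported in a common compact set, converge weakly to zero in $L^2$, and satisfy
\begin{equation}\label{equi}
\lim_{\delta\to0}\limsup_{n\to\infty}\sup_{0\leq r\leq\delta}\iint\big|g_n(y+r(1,v),v)-g_n(y,v)\big|\,dy\,dv=0 .
\end{equation}

\begin{lem}\label{avLem}
Let $g_n$ be negligible and $\eps_n\to0$. Let $(v,w,\omega)$ be random with an absolutely continuous law, and let $(U,\scrG)$ be one of the pairs
\[
(w,\sigma(v)),\qquad(w',\sigma(v,v')),\qquad(v',\sigma(v,w')).
\]
Then
\begin{equation}\label{av}
\EE\iint\Big|\EE\big[g_n(t,x+\eps_n\omega,U)\,\big|\,\scrG\big]\Big|^2dt\,dx\to0 .
\end{equation}
\end{lem}

\begin{proof}
Let $(U,\omega)$ and $(\tilde U,\tilde\omega)$ be two copies which are conditionally independent given $\scrG$. We claim that $(U,\tilde U)$ has a density on $\RR^{2d}$. This is clear for the first pair. For the others, note that $a=w'-v$ and $b=v'-v$ are orthogonal, and that the law of $(v,a,b)$ is absolutely continuous with respect to volume on $\RR^d\times\{a\cdot b=0\}$. This measure is symmetric in $a$ and $b$, so it suffices to treat the second pair. There $(U,\tilde U)=(v+a,v+\tilde a)$, and the law of $(v,b,a,\tilde a)$ is absolutely continuous with respect to $dv\,db\,da\,d\tilde a$, where $a,\tilde a$ range over $b^\perp$. Since $d\geq2$, the difference $a-\tilde a$ has a density on $\RR^d$. Given $(b,a,\tilde a)$, so does $v$. This proves the claim.

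The left side of \eqref{av} equals $\EE\int g_n(y+h_n,U)\,g_n(y,\tilde U)\,dy$, with $h_n=(0,\eps_n(\omega-\tilde\omega))$. The inner integral is uniformly bounded. After discarding an event of arbitrarily small probability, we may thus assume that the density $m$ of $(U,\tilde U)$ is bounded. Taking the unitary Fourier transform in $y$, we must estimate
\begin{equation}\label{four}
\EE\int e^{i\zeta\cdot h_n}\,\hat g_n(\zeta,U)\,\overline{\hat g_n(\zeta,\tilde U)}\,d\zeta .
\end{equation}
On $|\zeta|\leq K$ we may replace the exponential by $1$, with error $O(K\eps_n)$. For each $\zeta$ the functions $\hat g_n(\zeta,\cdot)$ tend weakly to zero in $L^2$, and $m$ is the kernel of a compact operator. By dominated convergence this part of \eqref{four} tends to zero.

The remaining part is at most $\|m\|_\infty\int_{|\zeta|>K}\big(\int|\hat g_n(\zeta,v)|\,dv\big)^2d\zeta$. In a fixed ball, the set of $v$ with $|\zeta\cdot(1,v)|\leq M$ has measure $O(M/K)$ when $|\zeta|>K$. By Cauchy-Schwarz these $v$ contribute $O(M/K)$. For $|\lambda|>M$, the mean of $|e^{ir\lambda}-1|^2$ over $0\leq r\leq1/M$ is at least $2-2\sin1$. The other $v$ therefore contribute at most a constant times
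\[
\sup_{0\leq r\leq1/M}\iint\big|g_n(y+r(1,v),v)-g_n(y,v)\big|^2dy\,dv .
\]
Let $n\to\infty$, then $K\to\infty$, and finally $M\to\infty$, using \eqref{equi}.
\end{proof}

\centerline{-----}

We now consider hard spheres of diameter $\eps$ whose centers move in $\Omega_\rho$. They collide elastically with one another, and their centers are reflected specularly at $\partial\Omega_\rho$. (For physical scatterers of radius $r$ one has $\rho^d=r+\eps/2$.) The initial configuration is a Poisson process on $\Omega_\rho\times\RR^d$ with intensity $\eps^{1-d}f_0$, conditioned on the absence of overlaps. There is no further randomness. Let $z_i(t)$ be the state of particle $i$, and define the correlation functions $F_s$ by
\begin{equation}
\int F_s(t)\,\varphi=\eps^{(d-1)s}\;\EE\sum_{i_1,\ldots,i_s\text{ distinct}}\varphi\big(z_{i_1}(t),\ldots,z_{i_s}(t)\big).
\end{equation}

\begin{thm}\label{NewtonThm}
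There is $c_d>0$ with the following property. Let $f_0$ be continuous and integrable, with $0\leq f_0\leq Ae^{-\beta|v|^2}$, and put $T_0=c_d\beta^{(d+1)/2}/A$. Then \eqref{K} has exactly one solution $f$ on $[0,T_0]$ that is bounded by a Gaussian in $v$. For $t\leq T_0$, $s\geq1$ and $\varphi\in C_c(\scrZ^s)$,
\begin{equation}\label{chaos}
\lim_{(\eps,\rho)\to(0,0)}\int F_s(t)\,\varphi=\int f(t)^{\otimes s}\varphi .
\end{equation}
In particular, for $\varphi\in C_c(\scrZ)$, the sum $\eps^{d-1}\sum_i\varphi(z_i(t))$ converges to $\int f(t)\varphi$ in mean square.
\end{thm}

No relation between $\eps$ and $\rho$ is assumed. The proof starts from Lanford's expansion, which we now recall.

A \emph{history} with $s$ roots and $n$ creations is specified by a point $Z_s\in\scrZ^s$, lags $0<\tau_1<\ldots<\tau_n<t$, labels $j_k\in\{1,\ldots,s+k-1\}$, signs $\sigma_k=\pm1$, and parameters $(\omega_k,w_k)\in\Sph\times\RR^d$. The roots start from $Z_s$ and move backwards under the hard-sphere flow in $\Omega_\rho$. Let $(x,v)$ be the state of particle $j_k$ at lag $\tau_k$. At that lag its child, particle $s+k$, is created at $(x+\eps\omega_k,w_k)$. If $\sigma_k=+1$, the velocities $v,w_k$ of parent and child are then replaced by $v',w_k'$. The backward flow now continues with one more particle. The weight of this creation is $\sigma_k(\sigma_k\omega_k\cdot(w_k-v))_+$, or zero if the child overlaps another particle or lies outside $\Omega_\rho$. Let $B$ be the product of the $n$ weights, and $Z^*$ the configuration at lag $t$. Then, for almost every admissible $Z_s$,
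\begin{equation}\label{series}
F_s(t,Z_s)=\sum_{n\geq0}\sum_{j,\sigma}\int B\;F_{s+n}(0,Z^*)\,\prod_{k=1}^nd\tau_k\,d\omega_k\,dw_k .
\end{equation}
For initial densities with Gaussian bounds, in a bounded container with piecewise smooth reflecting walls, this is proved in \cite{Spohn06}, \cite{Simonella}. Those proofs are written for $d=3$, but the dimension plays no role in them. Our case follows on intersecting $\Omega_\rho$ with a large ball, since the number of particles is almost surely finite and \eqref{bound} below permits dominated convergence.

At an admissible configuration, $F_m(0)$ equals $f_0^{\otimes m}$ times the probability that $m$ given balls of radius $\eps$ contain no particle center. Thus $F_1(0)\leq f_0$, and
\begin{equation}\label{init}
(1-Cm\eps)f_0^{\otimes m}\leq F_m(0)\leq f_0^{\otimes m}.
\end{equation}
Reflections conserve energy, so Lanford's estimate is unaffected by the scatterers. Indeed, put $E=\sum_{i\leq s}|v_i|^2+\sum_k|w_k|^2$, where $v_i$ are the velocities in $Z_s$. Then $F_{s+n}(0,Z^*)\leq A^{s+n}e^{-\beta E}$, and
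\[
\sum_{j,\sigma}|B|\leq\prod_{k=1}^n\Big((s+n)|w_k|+\sqrt{(s+n)E}\Big)
\leq\Big(\frac{s+n}{\sqrt\beta}\Big)^ne^{(n+\beta E)/2}\prod_{k=1}^n\big(1+\sqrt\beta|w_k|\big).
\]
The lags range over a set of volume $t^n/n!$, and $(s+n)^n/n!\leq e^{s+n}$. If $c_d$ is small and $t\leq T_0$, the $n$th term of \eqref{series}, with $|B|$ in place of $B$, is therefore at most
\begin{equation}\label{bound}
(eA)^s\,2^{-n}\,e^{-\beta\sum_{i\leq s}|v_i|^2/2}.
\end{equation}
The same majorant shows that $\max_k|w_k|>R$ contributes a uniformly small amount when $R$ is large.

We compare the true history with two simpler ones. In the \emph{free history} the particles ignore each other except at creations, and overlaps are allowed. It is made of \emph{rays} $\gamma^\rho(z)$: one for each root, one for each creation with $\sigma_k=-1$, and two for each creation with $\sigma_k=+1$. The \emph{limit history} is built in the same way with $\eps=0$, except that a ray starting at $z$ is drawn afresh from $\PP_z$. Note that for $\sigma_k=-1$ the parent stays on its old ray. We regard each ray as a path defined for all lags, although only part of it is used.

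In the next two lemmas we fix the $\tau_k$, $j_k$ and $\sigma_k$. We choose the roots and the $(\omega_k,w_k)$ independently and uniformly from large bounded sets, and let $(\eps,\rho)\to(0,0)$ along an arbitrary sequence.

\begin{lem}\label{treeLem}
The rays of the free history converge in law to those of the limit history, jointly with the roots and the $(\omega_k,w_k)$. The starting point of each ray has a uniformly bounded density.
\end{lem}

\begin{proof}
All positions and velocities up to lag $t$ stay in a fixed compact set. The maps $\gamma^\rho_\tau$ and $(x,v,w,\omega)\mapsto(x+\eps\omega,v',w',\omega)$ preserve Lebesgue measure. The second assertion follows by induction.

Let $G$ be a bounded continuous function on path space, and put $\bar G(z)=\EE_zG$. For a smooth compactly supported cutoff $\chi(t,z)$, we claim that
\begin{equation}\label{neg}
\chi(t,z)\big[G(\gamma^\rho(z))-\bar G(z)\big]\quad\text{is negligible.}
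\end{equation}
Weak convergence to zero is \eqref{MS}. Outside the set in \eqref{short}, and for $0\leq r\leq\delta$, the path $\gamma^\rho(x,v)$ is the shift of $\gamma^\rho(x+rv,v)$ by the lag $r$. As $r\to0$ this shift tends to the identity, uniformly on compact subsets of path space, and the paths are tight by \eqref{MS}. This gives \eqref{equi}.

We argue by induction on the number of creations. For the roots alone we use \eqref{MS}. Let $\scrH$ consist of all parameters and all rays introduced before the $k$th creation. The state $(x,v)$ of the parent at lag $\tau_k$ is a function of $\scrH$ and has a bounded density. The pair $(\omega,w)=(\omega_k,w_k)$ is independent of $\scrH$. Suppose first that $\sigma_k=+1$. We must find the limit of
\begin{equation}\label{step}
\EE\Big[H(\scrH)\,\psi(\omega,w)\,G_1\big(\gamma^\rho(x,v')\big)\,G_2\big(\gamma^\rho(x+\eps\omega,w')\big)\Big]
\end{equation}
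for bounded continuous $H,G_1,G_2$ and $\psi>0$. We absorb $\psi$ into the law $\lambda$ of $(\omega,w)$. Put $g_2=G_2\circ\gamma^\rho-\bar G_2$. If we replace $G_2\circ\gamma^\rho$ by $\bar G_2$ in \eqref{step}, the error is
\[
\int h(x,v)\,G_1\big(\gamma^\rho(x,v')\big)\,g_2(x+\eps\omega,w')\,dx\,dv\,d\lambda(\omega,w).
\]
Here $h$ is the density of $(x,v)$ multiplied by $\EE[H\,|\,x,v]$. It may oscillate in any way with $\eps$ and $\rho$, but it is uniformly bounded and supported in a fixed compact set. The first two factors depend only on $(x,v,v')$. The error thus tends to zero by Cauchy-Schwarz, \eqref{neg} and Lemma~\ref{avLem} for the pair $(w',\sigma(v,v'))$.

By continuity we may next replace $\bar G_2(x+\eps\omega,w')$ by $\bar G_2(x,w')$. The pair $(v',\sigma(v,w'))$ in Lemma~\ref{avLem}, with $\eps_n=0$, then allows us to replace $G_1\circ\gamma^\rho$ by $\bar G_1$. We are left with $\EE[H\psi\,\bar G_1(x,v')\bar G_2(x,w')]$. The integrand is a bounded function of $(\scrH,\omega,w)$ which is almost surely continuous for the limit law. By the induction hypothesis, the expectation converges to its value for the limit history.

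If $\sigma_k=-1$, the only new ray is $\gamma^\rho(x+\eps\omega,w)$, and we use the pair $(w,\sigma(v))$.
\end{proof}

\begin{lem}\label{recLem}
With probability tending to one, the true and the free history have the same weight $B$, and they coincide if $B\neq0$.
\end{lem}

\begin{proof}
We first show that in the limit history, almost surely, two particles occupy the same point only at the instant when one is created from the other. The roots start at distinct points, and almost surely no two of them are on a collision course. There are finitely many events (reflections and creations) up to lag $t$, and almost surely they occur at distinct lags. We go through them in order.

Given the history up to an event, every newly chosen velocity has a law that gives zero mass to each line in $\RR^d$. Indeed, after a reflection it has a density on a sphere, by \eqref{kernels}, and at a creation each of $w$, $v'$, $w'$ has a density on $\RR^d$. To be on a collision course with a particle located elsewhere, the new velocity would have to lie on one particular line. Finally, a parent and its child leave their common point with different velocities, so they cannot meet again before one of them undergoes another event. This proves the assertion.

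Now let $\delta$ be smaller than the gaps between the lags $\tau_1,\ldots,\tau_n,t$, and consider the free history. By \eqref{short} and the density bound, the following holds with probability $1-O(\delta)-o(1)$: no ray starts inside a scatterer, and for every $k$ neither parent nor child is reflected during $[\tau_k,\tau_k+\delta]$. If the weight of the $k$th creation is non-zero, then parent and child move apart during this interval.

Consider the minimal distance between particles, taken over all pairs and lags except for each parent-child pair during its interval $[\tau_k,\tau_k+\delta)$. By Lemma~\ref{treeLem} it converges in law to an almost surely positive random variable. It therefore exceeds $\eps$ with probability tending to one. In that case the true history agrees with the free one up to the first creation of weight zero, or throughout if there is none. Let $\delta\to0$.
\end{proof}

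\begin{proof}[Proof of Theorem \ref{NewtonThm}]
Integrate \eqref{series} against $\varphi$. By \eqref{bound} we may pass to the limit for fixed $n,j,\sigma,\tau$ and with $|w_k|\leq R$. The integrand is then bounded. By \eqref{init} and Lemma~\ref{recLem} we may replace it by $\varphi(Z_s)\,B\,f_0^{\otimes(s+n)}(Z^*)$, computed for the free history. This is an almost surely continuous function of the parameters and rays, so Lemma~\ref{treeLem} applies. Hence $F_s(t)$ converges weakly to
\begin{equation}\label{limseries}
f_s(t,Z_s)=\sum_{n\geq0}\sum_{j,\sigma}\int\EE\big[B\,f_0^{\otimes(s+n)}(Z^*)\big]\prod_{k=1}^nd\tau_k\,d\omega_k\,dw_k ,
\end{equation}
where the expectation refers to the limit history. This series also satisfies \eqref{bound}, so we may rearrange it freely.

The descendants of different roots are independent. Summing over all ways of interleaving their lags gives $f_s=f^{\otimes s}$, where $f=f_1$. Being a weak limit of $F_1$, the function $f$ is non-negative. This proves \eqref{chaos}, and the cases $s=1,2$ give the convergence in mean square.

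To identify $f$, condition on the first ray $\gamma$ of the root. Along $\gamma$ the root has $m\geq0$ children of sign $-1$, at lags $r_1<\ldots<r_m$. It then either reaches lag $t$, or has a child of sign $+1$ at some lag $\tau>r_m$. We sum over everything that happens on the other rays. The $i$th child of sign $-1$ contributes the factor $-Lf(t-r_i,\gamma_{r_i})$. The last step contributes $f_0(\gamma_t)$ or $Q^+(f,f)(t-\tau,\gamma_\tau)$. Integration over the $r_i$ and summation over $m$ produce the exponentials in \eqref{Psi}. Thus $f$ solves \eqref{K}.

For uniqueness, let $f,\tilde f\leq A'e^{-\beta'|v|^2}$ be solutions that agree up to time $t_1$. Put
\[
N=\operatorname*{ess\,sup}\;e^{(\beta'/2-\lambda(t-t_1))(1+|v|^2)}\,|f-\tilde f|(t,x,v),\qquad t_1\leq t\leq t_1+\frac{\beta'}{4\lambda}.
\]
Speed is constant along $\gamma$, and $|v'|^2+|w'|^2=|v|^2+|w|^2$. So \eqref{K} gives
\[
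N\leq CN\Big(\frac1\lambda+\sup_v\int_0^\infty(1+|v|)e^{-\lambda\tau(1+|v|^2)}d\tau\Big)\leq\frac{C'N}{\lambda},
\]
with $C'$ independent of $\lambda$ and $t_1$. Hence $N=0$ for $\lambda>C'$, and finitely many such steps cover $[0,T_0]$.
\end{proof}

\centerline{-----}

The restrictions on time and on the size of the data disappear if one starts from the Boltzmann equation
\begin{equation}\label{Boltz}
(\partial_t+v\cdot\nabla_x)f^\rho=Q(f^\rho,f^\rho)\quad\text{in }\Omega_\rho\times\RR^d,\qquad f^\rho|_{t=0}=f_0,
\end{equation}
with specular reflection at $\partial\Omega_\rho$. We use the mild form of the solutions of DiPerna and Lions \cite{DL}; for their construction in the presence of reflecting walls see Hamdache \cite{Hamdache}. Thus $f^\rho\geq0$ lies in $C([0,T];L^1)$. Along almost every billiard trajectory the gain and loss terms are integrable, and $f^\rho$ is absolutely continuous with derivative $Q(f^\rho,f^\rho)$. The conservation laws and the entropy inequality yield
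\begin{equation}\label{DLbounds}
\sup_{t\leq T}\int f^\rho\big(1+|x|^2+|v|^2+|\log f^\rho|\big)\,dz+\int_0^T\!\!\int D(f^\rho)\,dz\,dt\leq C_T
\end{equation}
with $C_T$ independent of $\rho$, where
\[
D(f)(v)=\iint(\omega\cdot(w-v))_+\big[f(v')f(w')-f(v)f(w)\big]\log\frac{f(v')f(w')}{f(v)f(w)}\,d\omega\,dw .
\]
We extend $f^\rho$ by zero inside the scatterers.

\begin{thm}\label{GlobalThm}
Let $T>0$ be arbitrary, and let $f_0\geq0$ satisfy $\int f_0(1+|x|^2+|v|^2+|\log f_0|)\,dz<\infty$. Let $f^\rho$ be any solutions of \eqref{Boltz} in the above sense that satisfy \eqref{DLbounds}. Then every sequence $\rho\to0$ has a subsequence along which $f^\rho(t)\to f(t)$ weakly in $L^1(\scrZ)$ for all $t\leq T$, where $f$ is a solution of \eqref{K}. Moreover, if $|\psi(v)|\leq1+|v|$, then $\int f^\rho\psi\,dv\to\int f\psi\,dv$ strongly in $L^1((0,T)\times\RR^d)$.
\end{thm}

\begin{proof}
Write $a_\rho=Lf^\rho$ and $b_\rho=Q^+(f^\rho,f^\rho)$. By \eqref{DLbounds} the functions $(1+|v|)f^\rho$ are equi-integrable and tight. We pass to a subsequence along which $f^\rho$ has a weak limit $f$ on $(0,T)\times\scrZ$, and $f^\rho_K=\min(f^\rho,K)$ has a weak limit $f_K$ for every integer $K$. Put $a=Lf$ and $b=Q^+(f,f)$.

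The functions $a_\rho$ are equi-integrable on $\{|v|\leq R\}$ for every $R$. As in \cite{DL} we have $b_\rho\leq Jf^\rho a_\rho+D(f^\rho)/\log J$ for all $J>1$. Consequently
\begin{equation}\label{gainUI}
b_\rho/(1+f^\rho)\quad\text{is equi-integrable on }\{|v|\leq R\}.
\end{equation}
In particular, the derivative of $\log(1+f^\rho)$ along billiard trajectories is bounded in $L^1(\{|v|\leq R\})$. Now $f_K^\rho$ is a bounded Lipschitz function of $\log(1+f^\rho)$. Together with \eqref{short}, this shows that $\chi(f^\rho_K-f_K)$ is negligible for every smooth cutoff $0\leq\chi\leq1$ with compact support in $(0,T)\times\scrZ$.

Write $\|g\|=\int(1+|v|)|g|\,dv$, which is a function of $(t,x)$. Put $g_\rho=\chi f_K^\rho$ and $g=\chi f_K$. By the choice of $K$ and $\chi$ we can make $\|f^\rho-g_\rho\|$ and $\|f-g\|$ arbitrarily small in $L^1$, uniformly in $\rho$. The first case of Lemma~\ref{avLem} therefore gives the strong convergence of velocity averages. It follows that
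\begin{equation}\label{aconv}
a_\rho\to a\quad\text{in }L^1(\{|v|\leq R\}).
\end{equation}

Next we write
\[
Q^+(g_\rho,g_\rho)-Q^+(g,g)=Q^+(g_\rho,g_\rho-g)+Q^+(g_\rho-g,g).
\]
All velocities that occur here are bounded. Integrate against an arbitrary function $H(t,x,v)$ with $|H|\leq1$, and regard $(v,w,\omega)$ as random, with density proportional to $(\omega\cdot(w-v))_+$ on a large bounded set. In the first term $H$ and $g_\rho$ depend only on $(t,x,v,v')$. In the second, $H$ and $g$ depend only on $(t,x,v,w')$. By the last two cases of Lemma~\ref{avLem}, both terms tend to zero uniformly in $H$, that is, in $L^1$. To remove the truncation we use
\[
\int\big|b_\rho-Q^+(g_\rho,g_\rho)\big|\,dv\leq C\,\|f^\rho-g_\rho\|\,\|f^\rho\|,
\]
and the same estimate for $f$. The first factor is uniformly small in $L^1$ and the second is bounded in $L^1$. Hence $\int|b_\rho-b|\,dv\to0$ in measure, and for every $M$
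\begin{equation}\label{bconv}
\min(b_\rho,M)\to\min(b,M)\quad\text{in }L^1_{\mathrm{loc}} .
\end{equation}

Now fix $t\leq T$, and let $z$ be random with a density $\varphi\in C_c(\scrZ)$. Each $\gamma_\tau^\rho(z)$, $\tau\leq t$, has a uniformly bounded density, supported in a fixed compact set. Except on the event $x\notin\Omega_\rho$, whose probability tends to zero, integration along the trajectory gives
\[
Y_\rho:=f^\rho(t,z)=\Psi_t(\gamma^\rho(z);f_0,a_\rho,b_\rho).
\]
We claim that $Y_\rho$ converges in law to $Y=\Psi_t(\gamma;f_0,a,b)\in[0,\infty]$, where $\gamma$ has law $\int\PP_z\,\varphi(z)\,dz$.

The initial value and the total variation of $\log(1+f^\rho)$ along the trajectory have bounded expectation. So $f^\rho\leq K$ along the whole trajectory, except with probability $O(1/\log K)$. When this bound holds, replacing $b_\rho$ by $\min(b_\rho,M)$ changes $\Psi_t$ by at most the integral of $(b_\rho-M)_+1_{\{f^\rho\leq K\}}$ along the trajectory. By \eqref{gainUI}, the expectation of this integral tends to zero as $M\to\infty$, uniformly in $\rho$. On the other hand $\Psi_t(\gamma;f_0,a,\min(b,M))$ increases to $Y$. It thus suffices to prove the claim with $b_\rho$ and $b$ truncated at a fixed level $M$.

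For non-negative data with $b_1,b_2\leq M$, two values of $\Psi_t$ with initial data $f_0,\tilde f_0$ and coefficients $(a_1,b_1)$, $(a_2,b_2)$ differ by at most
\[
|f_0-\tilde f_0|(\gamma_t)+\int_0^t|b_1-b_2|\,d\tau+\big(f_0(\gamma_t)+MT\big)\int_0^t|a_1-a_2|\,d\tau ,
\]
where the integrals are taken along the path. Both $\gamma^\rho_\tau$ and $\gamma_\tau$ have bounded densities. By \eqref{aconv} and \eqref{bconv} we may therefore replace all data by fixed bounded continuous functions, with an error that is arbitrarily small in probability. For such data $\Psi_t$ is almost surely continuous on path space, and the claim follows from \eqref{MS}.

By \eqref{DLbounds} the $Y_\rho$ are uniformly integrable, so $\EE Y_\rho\to\EE Y<\infty$. As $\varphi$ was arbitrary, $f^\rho(t)$ converges weakly to the right side of \eqref{K}, for every $t$. This limit equals $f(t)$ for almost every $t$, and we redefine $f$ at the remaining times.
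\end{proof}

\centerline{-----}

The time $T_0$ in Theorem~\ref{NewtonThm} does not depend on the scatterers. If the gas has density $\kappa\ll1$, the theorem thus covers times of order $1/\kappa$, during which each particle is reflected many times and diffuses through the array. Let $X$ be the displacement of the flight process at unit speed. Marklof and T\'oth \cite{MT} proved the invariance principle
\begin{equation}\label{MTeq}
\frac{X(n\,\cdot)}{\sqrt{n\log n}}\Longrightarrow\Sigma_dW\quad(n\to\infty),\qquad
\Sigma_d^2=\frac{2^{1-d}\,\mathrm{v}_{d-1}}{d^2(d+1)\zeta(d)} ,
\end{equation}
where $W$ is standard Brownian motion in $\RR^d$, and $\mathrm v_{d-1}$ is the volume of the unit ball in $\RR^{d-1}$. In particular $\Sigma_2^2=1/(2\pi^2)$. We deduce the macroscopic equation
\begin{equation}\label{heat}
\partial_tg=\tfrac12\Sigma_d^2\,|v|\,\Delta_xg+Q(g,g)
\end{equation}
for a density $g(t,x,v)$ that depends on $v$ only through $|v|$. Equations of this type, for the energy distribution of an electron gas, are known in semiconductor theory as spherical harmonics expansion models \cite{BD}. We understand \eqref{heat} in the form \eqref{K}, with the path $\gamma_\tau=(x+\Sigma_d\sqrt{|v|}\,W_\tau,v)$.

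\begin{thm}\label{HeatThm}
Let $g_0$ satisfy the hypotheses of Theorem~\ref{NewtonThm}, with corresponding time $T_0$, and suppose that $g_0$ depends on $v$ only through $|v|$. Then \eqref{heat} has exactly one solution $g$ on $[0,T_0]$ with datum $g_0$ that is bounded by a Gaussian in $v$. For $0<\kappa<1$ put $\ell=\sqrt{\kappa^{-1}\log\kappa^{-1}}$, and start the hard spheres with $f_0(x,v)=\kappa\,g_0(x/\ell,v)$. Write $z_i=(x_i,v_i)$. Then for $t\leq T_0$ and $\varphi\in C_c(\scrZ)$,
\begin{equation}
\lim_{\kappa\to0}\;\lim_{(\eps,\rho)\to(0,0)}\EE\,\bigg|\frac{\eps^{d-1}}{\kappa\ell^d}\sum_i\varphi\Big(\frac{x_i(t/\kappa)}{\ell},v_i(t/\kappa)\Big)-\int g(t)\,\varphi\bigg|^2=0 .
\end{equation}
\end{thm}

\begin{proof}
Theorem~\ref{NewtonThm} applies to $f_0$ up to time $T_0/\kappa$. It remains to show that $g^\kappa(t,x,v)=\kappa^{-1}f(t/\kappa,\ell x,v)$ converges to $g$ locally uniformly.

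The function $g^\kappa$ is given by the series \eqref{limseries} with $s=1$, datum $g_0$ and rescaled rays. The ray from $(x,v)$ has constant speed $|v|$, and its position at lag $\tau$ is $x+\ell^{-1}RX(|v|\tau/\kappa)$, where $R$ is a rotation depending on $v$. Brownian motion is isotropic. So \eqref{MTeq} shows that if the starting points converge to $(x,v)$ as $\kappa\to0$, then the positions converge in law to $x+\Sigma_d\sqrt{|v|}\,W_\tau$.

Let $g_n^\kappa$ be the term of the series with $n$ creations. It satisfies \eqref{bound} uniformly in $\kappa$. We show by induction that $g^\kappa_n$ converges locally uniformly in $(t,x,v)$ to a continuous function $g_n$ which is radial in $v$.

Decompose along the first ray, as in the proof of Theorem~\ref{NewtonThm}. Then $g_n^\kappa$ is a finite sum of expectations of time-ordered integrals along this ray. Each integrand is a product of factors $-Lg_m^\kappa$ and one factor $g_0$ or $Q^+(g_m^\kappa,g_{m'}^\kappa)$, with $m,m'<n$. For bounded speed these factors are uniformly bounded. By the induction hypothesis and \eqref{bound}, they converge locally uniformly to continuous limits. The operators $L$ and $Q^+$ commute with rotations, so these limits are radial in $v$. The limiting integrand therefore depends on the ray only through its position and its constant speed.

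It follows that $g_n^\kappa(t_\kappa,z_\kappa)$ converges whenever $(t_\kappa,z_\kappa)\to(t,z)$, and that the limit is the same expression with the Brownian path in place of the ray. This limit is radial in $v$, which completes the induction.

By \eqref{bound}, $g^\kappa$ converges locally uniformly to $g=\sum_ng_n$. Summing the recursion for the $g_n$ shows that $g$ solves \eqref{heat}. The uniqueness argument for Theorem~\ref{NewtonThm} applies unchanged, since it used only that speed is constant along the path.
\end{proof}

\centerline{-----}

The memory in \eqref{PDE} is visible in Theorem~\ref{HeatThm}. If the scatterers acted through the linear Boltzmann operator, the relevant length would be $\kappa^{-1/2}$ rather than $(\kappa^{-1}\log\kappa^{-1})^{1/2}$.

The lattice entered Theorems~\ref{NewtonThm} and \ref{GlobalThm} only through \eqref{short} and \eqref{MS}, the continuity of $\PP_z$, and the existence of densities for the flight lengths and directions. The proofs therefore apply to any configuration of disjoint scatterers with these properties; see \cite{MSmem} for limit theorems of the form \eqref{MS} in quasicrystals and other point sets. Whether Theorem~\ref{NewtonThm} extends to the whole lifespan of a regular solution of \eqref{K} remains open.

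\begin{thebibliography}{99}

\bibitem{BD} N. Ben Abdallah and P. Degond, On a hierarchy of macroscopic models for semiconductors, J. Math. Phys. 37 (1996), 3306--3333.

\bibitem{BCG} E. Bernard, E. Caglioti and F. Golse, Homogenization of the linear Boltzmann equation in a domain with a periodic distribution of holes, SIAM J. Math. Anal. 42 (2010), 2082--2113.

\bibitem{BBS} C. Boldrighini, L.A. Bunimovich and Ya.G. Sinai, On the Boltzmann equation for the Lorentz gas, J. Stat. Phys. 32 (1983), 477--501.

\bibitem{BGW} J. Bourgain, F. Golse and B. Wennberg, On the distribution of free path lengths for the periodic Lorentz gas, Comm. Math. Phys. 190 (1998), 491--508.

\bibitem{CG} E. Caglioti and F. Golse, On the Boltzmann-Grad limit for the two dimensional periodic Lorentz gas, J. Stat. Phys. 141 (2010), 264--317.

\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

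\bibitem{DL} R.J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, Ann. of Math. 130 (1989), 321--366.

\bibitem{Dolmaire} T. Dolmaire, About Lanford's theorem in the half-space with specular reflection, Kinet. Relat. Models 16 (2023).

\bibitem{GST} I. Gallagher, L. Saint-Raymond and B. Texier, From Newton to Boltzmann: hard spheres and short-range potentials, arXiv:1208.5753.

\bibitem{Gallavotti} G. Gallavotti, Divergences and the approach to equilibrium in the Lorentz and the wind-tree models, Phys. Rev. 185 (1969), 308--322.

\bibitem{Golse} F. Golse, On the periodic Lorentz gas and the Lorentz kinetic equation, arXiv:math/0703812.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988), 110--125.

\bibitem{Hamdache} K. Hamdache, Initial-boundary value problems for the Boltzmann equation: global existence of weak solutions, Arch. Rational Mech. Anal. 119 (1992), 309--353.

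\bibitem{Lanford} O.E. Lanford, Time evolution of large classical systems, Lecture Notes in Physics 38, Springer, 1975, 1--111.

\bibitem{LeBihan} C. Le Bihan, Boltzmann-Grad limit of a hard sphere system in a box with diffusive boundary conditions, arXiv:2104.04354.

\bibitem{Lions} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, J. Math. Kyoto Univ. 34 (1994), 391--427.

\bibitem{Lorentz} H. Lorentz, Le mouvement des \'electrons dans les m\'etaux, Arch. N\'eerl. 10 (1905), 336--371.

\bibitem{MS2d} J. Marklof and A. Str\"ombergsson, Kinetic transport in the two-dimensional periodic Lorentz gas, Nonlinearity 21 (2008), 1413--1422.

\bibitem{partI} J. Marklof and A. Str\"ombergsson, The distribution of free path lengths in the periodic Lorentz gas and related lattice point problems, Ann. of Math. 172 (2010), 1949--2033.

\bibitem{partII} J. Marklof and A. Str\"ombergsson, The Boltzmann-Grad limit of the periodic Lorentz gas, Ann. of Math. 174 (2011), 225--298.

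\bibitem{MSmem} J. Marklof and A. Str\"ombergsson, Kinetic theory for the low-density Lorentz gas, Mem. Amer. Math. Soc. 294 (2024).

\bibitem{MT} J. Marklof and B. T\'oth, Superdiffusion in the periodic Lorentz gas, Comm. Math. Phys. 347 (2016), 933--981.

\bibitem{OpenAI} OpenAI, The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals, preprint, 2026, github.com/openai/math.

\bibitem{Simonella} S. Simonella, Evolution of correlation functions in the hard sphere dynamics, J. Stat. Phys. 155 (2014), 1191--1221.

\bibitem{Spohn78} H. Spohn, The Lorentz process converges to a random flight process, Comm. Math. Phys. 60 (1978), 277--290.

\bibitem{Spohn06} H. Spohn, On the integrated form of the BBGKY hierarchy for hard spheres, arXiv:math-ph/0605068.

\end{thebibliography}

\end{document}
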